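\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{palatino,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}

\title{From Arbitrary Algorithms to Spectral Independence\\ and a Dichotomy for Sampling Colorings}
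\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that spectral independence is exactly the condition under which a family of bounded-degree spin systems remains tractable after a weak perturbation. If the family is spectrally independent, then the Glauber dynamics mixes in $O(n\log n)$ steps on all sufficiently weak perturbations of it. If it is not, then arbitrarily weak interactions, added along a graph of maximum degree three, make every local Markov chain exponentially slow and make the partition function $\NP$-hard to approximate. Hence any local chain with subexponential mixing time that tolerates weak perturbations implies optimal mixing of the Glauber dynamics. Unless $\NP=\RP$, so does any efficient approximate counting algorithm that tolerates them.

Our main application is to proper $q$-colorings of graphs of maximum degree $\Delta$ with precolored vertices, where no perturbation is needed. For all $\Delta\geq 4$ and $q\geq\Delta+2$, either the Glauber dynamics mixes in polynomial time on every instance, or it needs exponential time on some instances and approximate counting is $\NP$-hard. Moreover, unless $\NP=\RP$, an FPRAS for $q\geq\Delta+1$ implies $O(n\log n)$ mixing for $q\geq\Delta+2$ at every fixed degree. We do not prove the $\Delta+2$ conjecture. We show that its version with precolored vertices is equivalent to much weaker statements, and that it can fail only if no efficient algorithm exists at all.
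\end{abstract}

\section{Introduction}

Sampling from the Gibbs distribution of a spin system, and estimating its partition function, are basic tasks in statistical physics and theoretical computer science. The simplest algorithm is the Glauber dynamics, or down-up walk, which resamples one random vertex in each step. On graphs of bounded degree it mixes in $O(n\log n)$ steps whenever the distribution is \emph{spectrally independent} \cite{ALO20,CLV21}, meaning that its pairwise influence matrix has bounded eigenvalues under every pinning.

Several blackbox theorems explain why this condition appears so often. Liu \cite{Liu21} and Blanca et al.\ \cite{BCCPSV22} derive it from a contractive coupling for any local Markov chain. Anari et al.\ \cite{AJKPV24} derive it from a spectral gap of order $1/n$. These results start from a chain that is already about as fast as possible. They leave open whether spectral independence, and the Glauber dynamics itself, can fail throughout a regime in which some other algorithm succeeds.

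The question is most pressing for proper $q$-colorings of graphs of maximum degree $\Delta$. It is conjectured that an efficient algorithm exists for $q\geq\Delta+1$, and that the Glauber dynamics mixes rapidly for $q\geq\Delta+2$. Rapid mixing on general graphs was proved for $q>2\Delta$ by Jerrum \cite{Jer95}. The constant has since been lowered to $11/6$ \cite{Vig00}, slightly below that \cite{CDMPP19}, and, for large $\Delta$, to $1.809$ \cite{CV25}, $1.7408$ \cite{LO26} and nearly $1+1/e$ \cite{Yan26}. One can get close to $\Delta$ on special graphs \cite{CL26,Haq26}. In the remaining range, an efficient algorithm, subexponential mixing, polynomial mixing and optimal mixing appear to be four separate goals.

In this work we prove a converse to the spectral independence method: when spectral independence fails, a slightly perturbed system is computationally hard. For colorings we then remove the perturbation. The first three goals above turn out to be equivalent for each $q$ and $\Delta$, and they imply the fourth when the degree is lowered by one.

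\subsection{Our Contributions}

We work with \emph{admissible} families of spin systems: those with bounded degree and bounded weights that are permissive and totally connected (see Section~\ref{sec:spin}). This covers soft-constraint models with bounded weights, the hardcore model, and colorings with $q\geq\Delta+2$, on any class of bounded-degree graphs. Throughout, $n$ is the number of unpinned vertices. We first say what we mean by a weak perturbation and by hardness.

\begin{definition}[Weak Perturbation]
Let $\cC$ be a family of spin systems with $q$ spins, and let $\epsilon>0$. The family $\cC_\epsilon$ consists of all systems obtained as follows. Take a disjoint union of pinned members of $\cC$ and of isolated vertices with uniform spins. Choose a graph $F$ of maximum degree at most $3$ on its unpinned vertices. Then multiply the weight of each configuration $\sigma$ by
\[
\exp\Big(\sum_v f_v(\sigma_v)+\sum_{uv\in F}f_{uv}(\sigma_u,\sigma_v)\Big),
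\]
where the $f_v$ and $f_{uv}$ are arbitrary functions with values in $[-\epsilon,\epsilon]$.
\end{definition}

\begin{definition}[Hard Family]
A family $\cD$ of spin systems is \textbf{hard} if there is $\gamma>0$ for which both of the following hold.
\begin{enumerate}
\item For infinitely many $n$, some system in $\cD$ has the following property. Every Markov chain that preserves its Gibbs distribution and changes at most $\gamma n$ spins per step has mixing time at least $e^{\gamma n}$.
\item Unless $\NP=\RP$, no randomized polynomial-time algorithm approximates the partition function on $\cD$ within a factor $e^{\gamma n}$.
\end{enumerate}
\end{definition}
In statements about algorithms, all weights are assumed to be rational.

\begin{theorem}[Blackbox Comparison with Arbitrary Algorithms]\label{thm:blackbox}
Let $\cC$ be an admissible family of spin systems.
\begin{enumerate}
\item If $\cC$ is spectrally independent, then there is $\epsilon>0$ such that $\cC_\epsilon$ is spectrally independent and the Glauber dynamics mixes in $O(n\log n)$ steps on $\cC_\epsilon$.
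\item If $\cC$ is not spectrally independent, then $\cC_\epsilon$ is hard for every $\epsilon>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Some perturbation is necessary in the second part. At the uniqueness threshold, the hardcore model mixes in polynomial time but is not spectrally independent \cite{CCYZ25}. New edges are also necessary. The low-temperature Ising model on square grids is not spectrally independent, but it mixes in $e^{O(\sqrt n)}$ steps however its existing weights are perturbed.
\end{remark}

We now turn to colorings. Let $\cK(q,\Delta)$ be the family of uniform distributions over proper $q$-colorings of graphs of maximum degree at most $\Delta$, in which some vertices are precolored. Equivalently, these are the list-coloring instances with $L(v)\subseteq[q]$ and $|L(v)|\geq\deg(v)+q-\Delta$. Here we want a statement about the problem itself, with no weights or external fields. This needs a weaker form of spectral independence.

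For a distribution $\mu$ and a set $P$ of vertices, let $\chi_\mu(P)$ be the least number such that
\[
\Var_\mu\Big(\sum_{p\in P}\phi_p(\sigma_p)\Big)\leq\chi_\mu(P)\sum_{p\in P}\Var_\mu\phi_p(\sigma_p)
\qquad\text{for all }\phi_p:[q]\to\R.
\]
This is the largest eigenvalue of the influence matrix of the marginal of $\mu$ on $P$.

\begin{definition}[Boundary Spectral Independence]
A \textbf{port} of an instance in $\cK(q,\Delta)$ is an unpinned vertex of degree less than $\Delta$. We write $\Lambda(q,\Delta)$ for the supremum of $\chi_\mu(P)$ over all $\mu\in\cK(q,\Delta)$, where $P$ is the set of ports of $\mu$.
\end{definition}

\begin{theorem}[Dichotomy for Colorings]\label{thm:colorings}
Let $\Delta\geq4$ and $q\geq\Delta+1$.
\begin{enumerate}
\item Suppose $\Lambda(q,\Delta)<\infty$. Then the Glauber dynamics mixes in $O(n\log n)$ steps on $\cK(q,\Delta-1)$. If $q\geq\Delta+2$, it also mixes in $n^{O(1)}$ steps on $\cK(q,\Delta)$.
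\item Suppose $\Lambda(q,\Delta)=\infty$. Then $\cK(q,\Delta)$ is hard.
\end{enumerate}
The implied constants depend only on $q$ and $\Delta$.
\end{theorem}

Rapid mixing on $\cK(q,\Delta)$ gives an FPRAS by self-reducibility \cite{JVV86}. The following consequences are therefore immediate.

\begin{corollary}\label{cor:equiv}
Let $\Delta\geq4$ and $q\geq\Delta+2$. On $\cK(q,\Delta)$, the Glauber dynamics mixes in polynomial time if and only if some Markov chain that changes $o(n)$ spins per step mixes in $e^{o(n)}$ steps. Unless $\NP=\RP$, this is also equivalent to the existence of an FPRAS, and to the existence of a polynomial-time approximation within a factor $e^{o(n)}$.
\end{corollary}

\begin{corollary}
Suppose $\NP\neq\RP$, and suppose $\cK(q,\Delta)$ has an FPRAS for every fixed $\Delta$ and $q\geq\Delta+1$. Then the Glauber dynamics mixes in $O(n\log n)$ steps on $\cK(q,\Delta)$ for every fixed $\Delta\geq3$ and $q\geq\Delta+2$.
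\end{corollary}

\begin{remark}
We do not determine which case of Theorem~\ref{thm:colorings} holds for any new pair $(q,\Delta)$. Also, the hypotheses of the corollaries concern instances with precolored vertices, as does the definition of spectral independence. We do not know whether an algorithm for graphs without precolored vertices would suffice.
\end{remark}

\subsection{Main Technical Result}

Both hardness results come from one statement, which turns a single large eigenvalue in a finite system into coexisting phases in a large one.

A \textbf{gadget} is a spin system with a set $P$ of \textbf{leaves}. These are pairwise nonadjacent unpinned vertices of degree one with no vertex weights. For $\tau\in[q]^P$, let $T(\tau)$ be the total weight of the configurations that agree with $\tau$. We always assume $T>0$. Let $\rho\propto T$ be the law of the leaves. Let $\omega$ be such that $T(\tau)\leq e^{\omega}T(\tau')$ whenever $\tau$ and $\tau'$ differ at one leaf.

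Given vectors $h_p\in\R^q$ for $p\in P$, the \textbf{random gluing} $H_N$ is built from $N$ left copies and $N$ right copies of the gadget. For each $p\in P$, choose an independent uniform permutation $\pi_p$ of $[N]$. Identify leaf $p$ of the $i$th left copy with leaf $p$ of the $\pi_p(i)$th right copy. We call the resulting vertex a \textbf{joint of type $p$} and give it vertex weights $e^{h_p}$. We write $\osc(x)=\max_c x(c)-\min_c x(c)$.

\begin{theorem}[Main Technical]\label{thm:technical}
Suppose $\chi_\rho(P)>2$. Then there are vectors $h_p$ with $\osc(h_p)\leq3\omega$, a type $p_0$, a spin $c_0$, and numbers $\bar m\in(0,1)$, $\delta>0$ and $\Phi$ with the following property. Let $\nu$ and $Z$ be the Gibbs distribution and the partition function of $H_N$. Let $M$ be the fraction of joints of type $p_0$ that have spin $c_0$. For every $\zeta>0$ there is $\kappa>0$ such that, with probability $1-o(1)$ as $N\to\infty$,
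\begin{enumerate}
\item $\log Z=\Phi N+O(N^{2/3})$;
\item $\nu(|M-\bar m|\geq\delta+\zeta)\leq e^{-\kappa N}$;
\item $\nu(|M-\bar m-\delta|\leq\zeta)$ and $\nu(|M-\bar m+\delta|\leq\zeta)$ are both at least $e^{-O(N^{2/3})}$.
\end{enumerate}
\end{theorem}

The theorem assumes nothing about the gadget beyond one eigenvalue. In particular, it does not require us to identify the phases or to show that there are finitely many.

The polynomial mixing bound in Theorem~\ref{thm:colorings} needs a second idea. Pinning a vertex does not create a port, but deleting one does. We show that deleting a vertex can be one outcome of a Bayesian observation of a random coloring. A random set of observations of density $t$ then leaves behind ports of density proportional to $t$. These ports control the information gained from the next observation, up to a factor $O(1/t)$. Integrating over $t$ loses only a polynomial factor.

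\subsection{Related Work}

For antiferromagnetic two-spin systems, the boundary between rapid mixing and hardness is known because it has been located, at the uniqueness threshold of the tree \cite{Wei06,Sly10,SS14,ALO20,CLV21,CCYZ25}. Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV15} proved hardness for colorings with even $q<\Delta$, and for other models whose phases can be classified. Hardness for Ising models with a large interaction eigenvalue was studied in \cite{Kun24,GKK24}. On lattices, stability under small perturbations is a feature of complete analyticity \cite{DS87}, and the first part of Theorem~\ref{thm:blackbox} is an analogue for spectral independence.

Our proofs use several earlier ideas. Bounding a second moment through a multiplicative norm is due to \cite{GSV15}. The multiplicativity we need, for nonnegative tensors, appears in \cite{ZCH10}. Reductions from maximum cut through phases follow \cite{DFJ02,Sly10,SS14}. Trees that realize a dense set of fields were used for two-spin systems in \cite{GSV20}. Our observation processes are localization schemes in the sense of Chen and Eldan \cite{CE22}. Integrating a bound that blows up at one end of such a scheme is how polynomial mixing at criticality is proved in \cite{CCYZ25,CJMYZ26}. The eigenvalue argument in Section~\ref{sec:stability} is in the spirit of the trickle-down theorem \cite{Opp18}.

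\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects preliminaries. We prove Theorem~\ref{thm:technical} in Section~\ref{sec:gluing}, and derive hardness from it in Section~\ref{sec:hardness}. We prove Theorem~\ref{thm:blackbox} in Section~\ref{sec:blackbox} and Theorem~\ref{thm:colorings} in Section~\ref{sec:colorings}.

\section{Preliminaries}\label{sec:prelim}

We write $[q]=\{1,\dots,q\}$, and $\I_c$ for the indicator function of the spin $c$. The mixing time of a Markov chain is the time needed to come within total variation distance $1/4$ of stationarity from the worst starting state. We often use that $\E\Var(f\mid X)$ is the minimum of $\E(f-a(X))^2$ over all functions $a$.

\subsection{Spin Systems}\label{sec:spin}

A spin system consists of a graph $G=(V,E)$, vertex weights $w_v:[q]\to\R_{\geq0}$ and edge weights $w_{uv}:[q]^2\to\R_{\geq0}$. A configuration $\sigma\in[q]^V$ has weight $\prod_v w_v(\sigma_v)\prod_{uv\in E}w_{uv}(\sigma_u,\sigma_v)$. The partition function is the sum of these weights, and the Gibbs distribution $\mu$ is proportional to them. A \emph{pinning} fixes the spins of some vertices to an assignment of positive probability. Pinned vertices remain in the graph and count toward the degrees. The other vertices are \emph{free}.

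A system is \emph{permissive} if for every vertex $v$ and every assignment to its neighbors, some spin $c$ has $w_v(c)\prod_{u\sim v}w_{uv}(\sigma_u,c)>0$. It is \emph{totally connected} if under every pinning the support of $\mu$ is connected by single-site changes. A family is \textbf{admissible} if its members are permissive and totally connected, and there are constants $q,\Delta,b>0$ such that every member has $q$ spins, maximum degree at most $\Delta$, and all nonzero weights in $[b,1/b]$. Colorings are permissive when $q\geq\Delta+1$ and totally connected when $q\geq\Delta+2$.

\begin{fact}\label{fact:marginal}
There is $\beta=\beta(q,\Delta,b)>0$ such that, in a permissive system with these parameters and under any pinning, every spin of positive probability at a vertex has probability at least $\beta$.
\end{fact}
\begin{proof}
Given any configuration of positive weight, assign the desired spin to $v$, and then repair the free neighbors of $v$ one at a time using permissiveness. This map changes weights by a bounded factor and has boundedly many preimages.
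\end{proof}

\subsection{Spectral Independence and the Glauber Dynamics}

A family is \textbf{spectrally independent} if $\chi_\mu(V)$ is bounded uniformly over all of its members and all pinnings. This agrees with the definition in \cite{ALO20,CLV21,Liu21}. We write
\[
\cE_\mu(f)=\sum_{v}\E_\mu\Var_\mu(f\mid\sigma_{V\setminus v}),
\]
where the sum is over free vertices. The inequality $\Var_\mu f\leq C\cE_\mu(f)$ for all $f$ says that the Glauber dynamics has spectral gap at least $1/(Cn)$.

\begin{theorem}[\cite{CLV21,BCCPSV22}]\label{thm:clv}
Consider a totally connected spin system of maximum degree at most $\Delta$. Suppose that under every pinning, all nonzero marginals are at least $\beta$ and $\chi_\mu(V)\leq\chi$. Then there is $C=C(\Delta,\beta,\chi)$ such that $\Var_\mu f\leq C\cE_\mu(f)$ for all $f$, and the Glauber dynamics mixes in $O(Cn\log n)$ steps.
\end{theorem}

We will use spectral independence in the following dual form.

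\begin{fact}\label{fact:dual}
Let $e$ range over a collection of vertex sets. Suppose $\Var(\sum_e\phi_e(\sigma_e))\leq\Lambda\sum_e\Var\phi_e(\sigma_e)$ for all functions $\phi_e$. Then $\sum_e\Var\E[f\mid\sigma_e]\leq\Lambda\Var f$ for all $f$.
\end{fact}
\begin{proof}
Take $\phi_e=\E[f\mid\sigma_e]$. Then $\sum_e\Var\phi_e=\Cov(f,\sum_e\phi_e)\leq(\Var f\cdot\Lambda\sum_e\Var\phi_e)^{1/2}$.
\end{proof}

Large eigenvalues also survive a noisy channel.

\begin{fact}\label{fact:channel}
Let $\sigma\sim\mu$, where all nonzero marginals of $\mu$ are at least $\beta$. Let $\tau\in[q]^P$ be a random vector with law $\rho$. Suppose $\E[\psi(\tau_p)\mid\sigma]=\theta\psi(\sigma_p)$ for every $p\in P$ and every $\psi$ with $\sum_c\psi(c)=0$. Then $\chi_\rho(P)\geq\beta\theta^2\chi_\mu(P)/4$.
\end{fact}
\begin{proof}
Let the functions $\phi_p$ attain $\chi_\mu(P)$. We may assume they have mean zero and vanish off the support of $\sigma_p$, so that $\|\phi_p\|_\infty^2\leq\Var\phi_p/\beta$. Put $\psi_p=\phi_p-\frac1q\sum_c\phi_p(c)$. Then $\Var\psi_p(\tau_p)\leq4\Var\phi_p/\beta$. Conditioning on $\sigma$ gives $\Var\sum_p\psi_p(\tau_p)\geq\theta^2\Var\sum_p\phi_p(\sigma_p)$.
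\end{proof}

\section{Random Gluing and Phase Coexistence}\label{sec:gluing}

In this section we prove Theorem~\ref{thm:technical}. We show that the free energy of $H_N$ is the value of a finite-dimensional maximization problem. We also show that when $\chi_\rho(P)>2$, the fields can be chosen so that this problem has more than one solution.

\subsection{A Variational Problem}

A \emph{profile} $\alpha=(\alpha_p)_{p\in P}$ consists of one probability distribution on $[q]$ for each leaf. Define
\[
T_h(\tau)=T(\tau)\,e^{\frac12\sum_p h_p(\tau_p)},\qquad
R_h(\alpha)=\sum_\tau T_h(\tau)\prod_p\sqrt{\alpha_p(\tau_p)},\qquad
\|T_h\|=\max_\alpha R_h(\alpha).
\]
Thus $\|T_h\|$ is the injective norm of the tensor $T_h$. Let $K_h$ be the compact set of maximizers. Let $\rho_{h,\alpha}$ be the distribution on $[q]^P$ proportional to $T_h(\tau)\prod_p\sqrt{\alpha_p(\tau_p)}$.

\begin{lemma}\label{lem:stationary}
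If $\alpha\in K_h$, then $\alpha$ is positive and $\rho_{h,\alpha}$ has marginals $\alpha$. Moreover, for all $p,c,c'$,
\begin{equation}\label{eq:ratio}
\alpha_p(c)\leq e^{h_p(c)-h_p(c')+2\omega}\alpha_p(c').
\end{equation}
\end{lemma}
\begin{proof}
With the other coordinates fixed, $R_h(\alpha)=\langle r,\sqrt{\alpha_p}\rangle$ for a positive vector $r$. The entries of $re^{-h_p/2}$ are within a factor $e^\omega$ of each other. Since $\sqrt{\alpha_p}$ is a maximizing unit vector, it is proportional to $r$. This gives positivity and \eqref{eq:ratio}. The marginal of $\rho_{h,\alpha}$ at $p$ is proportional to $r\sqrt{\alpha_p}$, and hence equals $\alpha_p$.
\end{proof}

\begin{lemma}\label{lem:two}
If $\chi_\rho(P)>2$, then there is $h$ with $\osc(h_p)\leq3\omega$ for all $p$ and $|K_h|\geq2$.
\end{lemma}
\begin{proof}
Let $\alpha^0$ be the profile of marginals of $\rho$, and let $F(h)=2\log\|T_h\|$. The function $F(h)-\langle h,\alpha^0\rangle$ is convex and is unchanged when a constant is added to any $h_p$. Testing $R_h$ on point masses gives $F(h)\geq2\log\min T+\sum_p\max_c h_p(c)$. As $\alpha^0$ is positive, $F(h)-\langle h,\alpha^0\rangle$ tends to infinity with $\sum_p\osc(h_p)$. So it has a minimizer $h$.

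The function $F$ is the maximum of the smooth convex functions $h\mapsto2\log R_h(\alpha)$. The gradient of such a function is the profile of marginals of $\rho_{h,\alpha}$. By Danskin's theorem \cite{Dan67} and Lemma~\ref{lem:stationary}, the subdifferential of $F$ at $h$ is the convex hull of $K_h$. Hence $\alpha^0$ lies in this convex hull, and so it satisfies \eqref{eq:ratio}. The entries of $\alpha^0_p$ are within a factor $e^\omega$ of each other. It follows that $\osc(h_p)\leq3\omega$.

Suppose $K_h$ is a single point, which must then be $\alpha^0$. The distributions $\rho_{h,\alpha^0}$ and $\rho$ have the same marginals, and the logarithm of their ratio is a sum of one-variable functions. So the two relative entropies between them sum to zero, and $\rho_{h,\alpha^0}=\rho$. Choose $\phi_p$ with $\Var_\rho\sum_p\phi_p>2\sum_p\Var_\rho\phi_p$, and let $\alpha_p^t\propto\alpha_p^0e^{2t\phi_p}$. Then
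\[
\log\frac{R_h(\alpha^t)}{R_h(\alpha^0)}
=\log\E_\rho e^{t\sum_p\phi_p}-\frac12\sum_p\log\E_\rho e^{2t\phi_p}
=\frac{t^2}{2}\Big(\Var_\rho\sum_p\phi_p-2\sum_p\Var_\rho\phi_p\Big)+O(t^3).
\]
This is positive for small $t>0$, which contradicts $\alpha^0\in K_h$.
\end{proof}

\subsection{Moments of the Partition Function}

Fix $h$. The spins of the joints of $H_N$ are described by the leaf configurations $\tau^1,\dots,\tau^N\in[q]^P$ of the left copies. Their \emph{empirical profile} records, for each $p$, the fraction of joints of type $p$ with each spin. Let $Z_\alpha$ be the contribution to $Z$ of the configurations with empirical profile $\alpha$. There are $N^{O(1)}$ possible values of $\alpha$.

\begin{lemma}\label{lem:moments}
We have $\E Z_\alpha\leq N^{O(1)}R_h(\alpha)^{2N}$ for all $\alpha$, and $\E Z^2\leq N^{O(1)}\|T_h\|^{4N}$. For each $\alpha^*\in K_h$ and all large $N$, there is $\alpha$ with $\|\alpha-\alpha^*\|_\infty\leq N^{-1/3}$ and $\E Z_\alpha\geq N^{-O(1)}\|T_h\|^{2N}$.
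\end{lemma}
\begin{proof}
Let $W_\alpha$ be the sum of $\prod_iT_h(\tau^i)$ over all sequences with empirical profile $\alpha$. Let $B_\alpha$ be the number of such sequences, which is a product of multinomial coefficients. A left sequence and a right sequence with profile $\alpha$ are matched by the permutations with probability $1/B_\alpha$. Hence
\[
\E Z_\alpha=W_\alpha^2/B_\alpha.
\]
For a profile $x$, write $x^{N\alpha}=\prod_{p,c}x_p(c)^{N\alpha_p(c)}$. We use the standard bounds $B_\alpha\geq N^{-O(1)}/\alpha^{N\alpha}$ and $B_\alpha\leq1/x^{N\alpha}$. Expanding $R_h(\alpha)^N$ shows that $W_\alpha\alpha^{N\alpha/2}\leq R_h(\alpha)^N$, which gives the first claim.

Next, $Z^2$ is the partition function of the same gluing for the tensor $T_h\otimes T_h$ with spins $[q]^2$. By the first claim, it suffices to show $\|T_h\otimes T_h\|\leq\|T_h\|^2$. Let the $U_p$ be nonnegative $q\times q$ matrices of Frobenius norm one. Since $T_h\geq0$,
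\[
\sum_{\tau,\tau'}T_h(\tau)T_h(\tau')\prod_pU_p(\tau_p,\tau'_p)
\leq\|T_h\|\sum_\tau T_h(\tau)\prod_p\|U_p(\tau_p,\cdot)\|_2\leq\|T_h\|^2 .
\]

Finally, draw $\tau^1,\dots,\tau^N$ independently from $\rho_{h,\alpha^*}$. Their empirical profile equals $\alpha$ with probability $W_\alpha(\alpha^*)^{N\alpha/2}/\|T_h\|^N$. By Lemma~\ref{lem:stationary} and Chebyshev's inequality, this probability is at least $N^{-O(1)}$ for some $\alpha$ within $N^{-1/3}$ of $\alpha^*$. For this $\alpha$ we get $\E Z_\alpha\geq W_\alpha^2(\alpha^*)^{N\alpha}\geq N^{-O(1)}\|T_h\|^{2N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
Take $h$ from Lemma~\ref{lem:two}, and put $\Phi=2\log\|T_h\|$. Choose $p_0,c_0$ so that $\alpha_{p_0}(c_0)$ is not constant on $K_h$. Let $\bar m-\delta$ and $\bar m+\delta$ be its minimum and maximum on $K_h$.

Fix $\alpha^*\in K_h$, and take the nearby profile $\alpha$ from Lemma~\ref{lem:moments}. Since $Z_\alpha\leq Z$, the Paley--Zygmund inequality gives $Z_\alpha\geq N^{-O(1)}e^{\Phi N}$ with probability at least $N^{-O(1)}$. Now view $Z_\alpha$ as a sum over left sequences. A transposition in one permutation changes one leaf in each of two right copies, so it changes $\log Z_\alpha$ by at most $2\omega$. By Azuma's inequality, $\log Z_\alpha$ is within $N^{2/3}$ of its mean except with probability $e^{-\Omega(N^{1/3})}$. Together these show that with probability $1-o(1)$,
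\begin{equation}\label{eq:lower}
\log Z_\alpha\geq\Phi N-O(N^{2/3}).
\end{equation}
Markov's inequality gives $\log Z\leq\Phi N+O(\log N)$ with probability $1-o(1)$, which proves the first item. The third item follows by applying \eqref{eq:lower} to two points of $K_h$ that attain the minimum and the maximum.

For the second item, the profiles with $|\alpha_{p_0}(c_0)-\bar m|\geq\delta+\zeta$ form a compact set disjoint from $K_h$. On this set $R_h\leq e^{-\kappa}\|T_h\|$ for some $\kappa>0$. By Lemma~\ref{lem:moments}, their expected contribution to $Z$ is at most $N^{O(1)}e^{(\Phi-2\kappa)N}$. Markov's inequality and the first item finish the proof.
\end{proof}

\section{From Phase Coexistence to Hardness}\label{sec:hardness}

Fix a gadget with $\chi_\rho(P)>2$ and the data given by Theorem~\ref{thm:technical}. We call the $N$ joints of type $p_0$ the \emph{terminals} of $H_N$. We will connect terminals by interactions that are weak even compared with the gap $\delta$ between the phases. The first step is to show that, when placed at random, such interactions see only empirical frequencies.

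Take $m$ disjoint copies of a fixed outcome of $H_N$, with Gibbs distribution $\nu^{\otimes m}$. Give each copy $N$ \emph{positions}. Fix a collection of disjoint pairs $e$ of positions, each with a function $J_e:[q]^2\to[-\eta,\eta]$, where $\eta\leq1$. Assign the terminals of each copy to its positions by an independent uniform permutation. Let $X(\sigma)$ be the sum of the $J_e$, evaluated at the spins in the corresponding positions. Let $\bar X(\sigma)$ be its expectation over the permutations. If $\alpha^i$ is the empirical distribution of the terminal spins in copy $i$, and $e$ joins copies $i(e)$ and $j(e)$, then
\begin{equation}\label{eq:mean}
\bar X=\sum_e\langle\alpha^{i(e)},J_e\,\alpha^{j(e)}\rangle+O(\eta m).
\end{equation}
The error term comes from the pairs that lie within one copy.

\begin{lemma}\label{lem:meanfield}
For every fixed event $S$ of positive probability, with probability $1-o(1)$ as $N\to\infty$,
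\[
\Big|\log\E_{\nu^{\otimes m}}[\I_Se^{X}]-\log\E_{\nu^{\otimes m}}[\I_Se^{\bar X}]\Big|\leq8\eta^2mN+(mN)^{2/3}.
\]
\end{lemma}
\begin{proof}
For fixed $\sigma$, a transposition changes $X$ by at most $4\eta$. Revealing the permutations one entry at a time gives a martingale with $mN$ increments, each at most $4\eta$ in absolute value. Hence $\E e^{X-\bar X}\leq e^{8\eta^2mN}$ and $\E(X-\bar X)^2\leq16\eta^2mN$, where the expectations are over the permutations.

Let $\nu'\propto\I_Se^{\bar X}\nu^{\otimes m}$. The difference to be bounded is $\log\E_{\nu'}e^{X-\bar X}$. The upper bound follows from Markov's inequality. By Jensen's inequality, the difference is at least $\E_{\nu'}(X-\bar X)$. This has second moment at most $16\eta^2mN$, so Chebyshev's inequality gives the lower bound.
\end{proof}

\begin{definition}[Coupler]
A \textbf{coupler} of strength $\eta$ and sign $\pm$ is a list of $s$ functions $J_1,\dots,J_s:[q]^2\to\R$, each of size $O(\eta)$, such that
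\[
\sum_{k=1}^sJ_k(x,y)=\pm\eta\,(\I_{c_0}(x)-\bar m)(\I_{c_0}(y)-\bar m)+o(\eta).
\]
Here $s$ is fixed and $\eta$ tends to zero along some sequence. Placing a coupler between two copies of $H_N$, possibly equal, uses $s$ pairs of positions, one for each $J_k$.
\end{definition}

A \emph{network} consists of $m$ copies of $H_N$ with couplers placed on disjoint positions, so that its weights are multiplied by $e^X$. We say that a family $\cD$ \textbf{realizes} the gadget if there are couplers of both signs and of arbitrarily small strength with the following property. For every fixed $\xi>0$, each network can be converted in polynomial time into a member of $\cD$ with $\Theta(mN)$ vertices, whose free vertices include the joints. For every assignment to the joints, its total weight must equal that of the network, up to a known constant and a factor $e^{\pm\xi mN}$.

\begin{proposition}\label{prop:hard}
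If $\cD$ realizes a gadget with $\chi_\rho(P)>2$, then $\cD$ is hard.
\end{proposition}
\begin{proof}
In this proof, $o_\eta(1)$ denotes a quantity that is arbitrarily small if $\eta$ is small and then $N$ is large.

\emph{Slow mixing.} Take one copy of $H_N$, and place $N'=\lfloor N/2s\rfloor$ couplers of positive sign within it. By \eqref{eq:mean}, we have $\bar X=\eta N'((M-\bar m)^2+o_\eta(1))$. Define
\[
S_+=\{M>\bar m+\delta/2\},\qquad S_-=\{M<\bar m-\delta/2\},\qquad S_0=\{|M-\bar m|\leq\delta/2\}.
\]
Apply Theorem~\ref{thm:technical} with $\zeta=\delta/10$, and then Lemma~\ref{lem:meanfield}. For some outcome of the random choices,
\[
\log\E_\nu[\I_{S_\pm}e^X]\geq\eta N'(0.81\delta^2-o_\eta(1)),\qquad
\log\E_\nu[\I_{S_0}e^X]\leq\eta N'(0.25\delta^2+o_\eta(1)).
\]
Fix $\eta$ small, and then $\xi$ small. The corresponding member $\mu$ of $\cD$ satisfies $\mu(S_0)\leq e^{-\Omega(N)}\min\{\mu(S_+),\mu(S_-)\}$. One of $S_+,S_-$ has probability at most $1/2$. A chain that changes at most $\delta N/2$ spins per step can leave this set only by entering $S_0$. So the stationary flow out of it is at most $\mu(S_0)$, and the mixing time is $e^{\Omega(N)}$ by the bottleneck bound \cite[Chapter 7]{LPW17}.

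\emph{Inapproximability.} There is $\epsilon_0>0$ such that it is $\NP$-hard to approximate the maximum cut of an $m$-vertex cubic graph $\Gamma$ within an additive error $\epsilon_0m$ \cite{AK00}. Given $\Gamma$, put $N=m$, sample $H_N$, and take one copy of it for each vertex of $\Gamma$. For each edge of $\Gamma$, place $N'=\lfloor N/3s\rfloor$ couplers of negative sign between the corresponding copies. Let $x_i=M_i-\bar m$, where $M_i$ is the value of $M$ in copy $i$. Then
\[
\bar X=\eta N'\big(Q(x)+o_\eta(1)m\big),\qquad\text{where } Q(x)=-\sum_{ij\in E(\Gamma)}x_ix_j.
\]
Since $Q$ is multilinear, its maximum over $[-\delta,\delta]^m$ is attained at a vertex of the cube. It therefore equals $Q^*=\delta^2(2\,\mathrm{maxcut}(\Gamma)-3m/2)$.

Fix $\zeta>0$. Restrict every $x_i$ to lie within $\zeta$ of an optimal vertex of the cube. The third item of Theorem~\ref{thm:technical} gives
\[
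\log\E_{\nu^{\otimes m}}e^{\bar X}\geq\eta N'\big(Q^*-O(\zeta)m-o_\eta(1)m\big).
\]
For the upper bound, let $k$ be the number of copies with $|x_i|\geq\delta+\zeta$. Then $Q(x)\leq Q^*+O(\zeta)m+6k$. If $6\eta\leq\kappa$, the second item of Theorem~\ref{thm:technical} gives $\E e^{6\eta N'k}\leq(1+e^{(6\eta-\kappa)N})^m\leq2^m$. Now apply Lemma~\ref{lem:meanfield} and the first item of Theorem~\ref{thm:technical}. With probability $1-o(1)$, the logarithm of the partition function of the network is
\[
\Phi mN+\eta N'\big(Q^*\pm O(\zeta)m\pm o_\eta(1)m\big).
\]
Choose $\zeta$, then $\eta$, and then $\xi$ and $\gamma$ to be sufficiently small constants. An approximation within $e^{\gamma n}$ for the corresponding member of $\cD$ then determines $\mathrm{maxcut}(\Gamma)$ within $\epsilon_0m$. The gadget and the constants do not depend on $\Gamma$, and the constants are needed only to fixed precision. So such an algorithm gives $\NP\subseteq\mathsf{BPP}$, and hence $\NP=\RP$.
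\end{proof}

\section{Spectral Independence and Weak Perturbations}\label{sec:blackbox}

We now prove the two parts of Theorem~\ref{thm:blackbox}.

\subsection{Spectral Independence Is Stable}\label{sec:stability}

The idea is to view a perturbed system as a mixture of pinned copies of the original system, and to show that the pins carry little information.

\begin{proof}[Proof of Theorem~\ref{thm:blackbox}, Part 1]
Disjoint unions of pinned members of $\cC$ and of isolated vertices again form an admissible, spectrally independent family. Let $\chi$ be its spectral independence bound, and let $C$ be the constant from Theorem~\ref{thm:clv}.

Consider a member $\mu'$ of $\cC_\epsilon$, under an arbitrary pinning. We can write
\[
\mu'(\sigma)\propto\mu(\sigma)\prod_e(1+g_e(\sigma_e)),\qquad0\leq g_e\leq\epsilon':=e^{2\epsilon}-1.
\]
Here $\mu$ is a pinned union as above, and $e$ ranges over the vertices and the edges of $F$. Each vertex lies in at most four sets $e$, and each $e$ has at most two vertices. So under every further pinning of $\mu$,
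\[
\Var\sum_e\phi_e\leq C\,\cE\Big(\sum_e\phi_e\Big)\leq8C\sum_e\Var\phi_e.
\]
Thus Fact~\ref{fact:dual} applies with $\Lambda=8C$.

Given $\sigma\sim\mu'$, define independent observations $Y_e$. With probability $g_e(\sigma_e)/(1+g_e(\sigma_e))$ let $Y_e=\sigma_e$, and otherwise let $Y_e=*$. The joint weight of $(\sigma,Y)$ is $\mu(\sigma)\prod_{e:Y_e\neq*}g_e(Y_e)\I[\sigma_e=Y_e]$. So the law of $\sigma$ given $Y$ is the pinning $\mu^Y$ of $\mu$ to the revealed spins.

Fix a function $f$, and let $u(Y)=\E[f\mid Y]$. Write $Y^e$ for $Y$ with its coordinate $e$ replaced by $*$. The Efron--Stein inequality, applied conditionally on $\sigma$, gives
\[
\E\Var(u\mid\sigma)\leq\sum_e\E\big(u(Y)-u(Y^e)\big)^2.
\]
Suppose $y_e=*$, and let $y'$ be $y$ with this coordinate replaced by a value $a$. Then
\[
\Pr[Y=y']=\Pr[Y=y]\,\mu^y(\sigma_e=a)\,g_e(a),\qquad u(y')=\E_{\mu^y}[f\mid\sigma_e=a],\qquad u(y)=\E_{\mu^y}f.
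\]
Therefore, by Fact~\ref{fact:dual},
\begin{equation}\label{eq:twoblock}
\E\Var(u\mid\sigma)\leq\epsilon'\,\E\sum_e\Var_{\mu^Y}\E_{\mu^Y}[f\mid\sigma_e]\leq8C\epsilon'\,\E\Var(f\mid Y).
\end{equation}

The operator $f\mapsto\E[\E[f\mid Y]\mid\sigma]$ on $L^2(\mu')$ is self-adjoint and positive semidefinite. It is irreducible, because every $\sigma$ can produce the observation $Y\equiv*$. So its second eigenvalue $\theta$ is less than one. Let $f$ be a corresponding eigenfunction with mean zero and variance one. Then $\Var u=\theta$ and $\E[u\mid\sigma]=\theta f$, so \eqref{eq:twoblock} reads
\[
\theta-\theta^2\leq8C\epsilon'(1-\theta).
\]
Hence $\theta\leq8C\epsilon'$, which is at most $1/2$ for small $\epsilon$. It follows that $\Var_{\mu'}f\leq2\,\E\Var(f\mid Y)$ for every $f$. For $f=\sum_v\phi_v(\sigma_v)$ this gives
\[
\Var_{\mu'}f\leq2\chi\sum_v\E\Var(\phi_v\mid Y)\leq2\chi\sum_v\Var_{\mu'}\phi_v .
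\]
So $\cC_\epsilon$ is spectrally independent. It is also admissible, since the perturbation adds at most three to each degree and does not change the support. Theorem~\ref{thm:clv} gives the mixing time.
\end{proof}

\subsection{Spectral Independence Is Necessary}

\begin{proof}[Proof of Theorem~\ref{thm:blackbox}, Part 2]
Fix $\epsilon>0$ and a rational $\epsilon_1\in(0,\epsilon/4)$. Let $\mu$ be a pinned member of $\cC$, and let $P$ be its set of free vertices. Attach a leaf to each vertex of $P$ by an edge with weight $1+\epsilon_1\I[x=y]$. This does not change the law of the original vertices, and it gives a gadget with $\omega\leq\epsilon_1$. Fact~\ref{fact:channel} applies with $\theta=\epsilon_1/(q+\epsilon_1)$. Since $\chi_\mu(P)$ is unbounded, we can choose $\mu$ so that $\chi_\rho(P)>2$.

After adding constants, the fields from Theorem~\ref{thm:technical} satisfy $\|h_p\|_\infty\leq3\epsilon_1<\epsilon$. As couplers we use the single functions $\pm\eta(\I_{c_0}(x)-\bar m)(\I_{c_0}(y)-\bar m)$ with $\eta<\epsilon$. In any network, each original vertex meets one new edge and each joint meets at most three. So the network belongs to $\cC_\epsilon$. Rounding its new weights to rationals changes the weight of a configuration by at most a factor $e^{\pm\xi mN}$. Hence $\cC_\epsilon$ realizes the gadget, and it is hard by Proposition~\ref{prop:hard}.
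\end{proof}

\section{A Dichotomy for Proper Colorings}\label{sec:colorings}

We now prove Theorem~\ref{thm:colorings}. Throughout this section $\Delta\geq4$ and $q\geq\Delta+1$, and all constants may depend on $q$ and $\Delta$. We state the two main steps first.

\begin{lemma}\label{lem:colhard}
There is $\Lambda_0=\Lambda_0(q,\Delta)$ such that if $\Lambda(q,\Delta)>\Lambda_0$, then $\cK(q,\Delta)$ is hard.
\end{lemma}

\begin{lemma}\label{lem:colpoly}
If $q\geq\Delta+2$ and $\Lambda(q,\Delta)<\infty$, then $\Var_\mu f\leq n^{O(1)}\cE_\mu(f)$ for all $\mu\in\cK(q,\Delta)$ and all $f$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:colorings}]
The second part follows from Lemma~\ref{lem:colhard}. Suppose that $\Lambda(q,\Delta)<\infty$. Every free vertex of an instance in $\cK(q,\Delta-1)$ is a port when the instance is viewed in $\cK(q,\Delta)$. So $\cK(q,\Delta-1)$ is spectrally independent. It is admissible because $q\geq(\Delta-1)+2$, and Theorem~\ref{thm:clv} gives $O(n\log n)$ mixing.

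If $q\geq\Delta+2$, then Lemma~\ref{lem:colpoly} gives spectral gap $n^{-O(1)}$ on $\cK(q,\Delta)$. The Glauber dynamics has nonnegative eigenvalues, and every coloring has probability at least $q^{-n}$. So the mixing time is $n^{O(1)}$.
\end{proof}

\begin{remark}
For $q\geq\Delta+2$, the two lemmas show that $\Lambda(q,\Delta)$ is either at most $\Lambda_0$ or infinite. So if rapid mixing fails on $\cK(q,\Delta)$, the failure is certified by a covariance computation on a single finite graph.
\end{remark}

\subsection{Fields and Couplers from Colorings: Proof of Lemma~\ref{lem:colhard}}

We must build fields and couplers from uncolored and precolored vertices alone. Put $\lambda=-1/(q-1)$, so that $|\lambda|\leq1/4$. The number of proper colorings of a path with $k$ edges whose ends have colors $x$ and $y$ is proportional to
\begin{equation}\label{eq:path}
\Pi_k(x,y)=\frac1q+\lambda^k\Big(\I[x=y]-\frac1q\Big).
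\end{equation}

Attach a tree, possibly with precolored leaves, to a vertex by one edge. The tree \emph{exerts the field} $x\in\R^q$ if the number of its colorings compatible with color $c$ at that vertex is proportional to $e^{x(c)}$. We regard fields modulo constants, with the norm $|x|=\osc(x)$. Let $\cR$ be the set of fields exerted by trees of maximum degree at most three, counting the attaching edge.

\begin{lemma}\label{lem:dense}
There is $r>0$ such that the closure of $\cR$ contains the ball $\{|x|\leq r\}$.
\end{lemma}
\begin{proof}
A single free vertex exerts the field $0$. Joining two trees at a new root shows that if $x,x'\in\cR$, then $\Theta(x+x')\in\cR$, where
\[
\Theta(z)(c)=\log\Big(1-\frac{e^{z(c)}}{\sum_{c'}e^{z(c')}}\Big).
\]
Modulo constants, $\Theta$ is smooth, $\Theta(0)=0$, and the derivative of $\Theta$ at $0$ is $\lambda$ times the identity. By \eqref{eq:path}, long paths ending at a precolored vertex give arbitrarily small $t\neq0$ such that $t\I_c\in\cR$ for all $c$.

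We first show that $\cR$ contains a fine net near the origin. Fix $j$ with $2^j\geq4q^2$, and consider a complete binary tree of depth $j$. Feed it $k_c$ inputs equal to $t\I_c$ for each color $c$, where $0\leq k_c\leq4q$, and let its other inputs be $0$. It exerts the field $\lambda^jt\sum_ck_c\I_c+O(t^2)$. Put $r=2|\lambda^jt|$. Every field of norm at most $2qr$ is within $r/2$ of one of the main terms. So for small $t$, every such field is within $r$ of $\cR$.

By taking $t$ smaller, we may also assume that $\Theta$ is $\frac13$-Lipschitz on the ball of radius $2qr$, and that every $y$ with $|y|\leq r$ equals $\Theta(z)$ for some $z$ with $|z|\leq qr$. Let $d\leq r$ be the supremum of the distance to $\cR$ over the ball of radius $r$, and suppose $d>0$. Given $y=\Theta(z)$ as above, choose $x\in\cR$ with $|z-x|\leq r$. Then choose $x'\in\cR$ with $|z-x-x'|\leq2d$. The field $\Theta(x+x')$ lies in $\cR$ and is within $2d/3$ of $y$. Hence $d\leq2d/3$, a contradiction.
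\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:colhard}]
Fix $k\geq2$ so large that $\omega=\log(\max\Pi_k/\min\Pi_k)$ satisfies $3\omega\leq r/2$. Put $\Lambda_0=8/(\beta\lambda^{2k})$, with $\beta$ from Fact~\ref{fact:marginal}. Take an instance whose set $P$ of ports has $\chi_\mu(P)>\Lambda_0$. Attach to each port a path of $k$ new free vertices, and let the far ends be the leaves. Then $T(\tau)$ is proportional to $\E_\mu\prod_p\Pi_k(\sigma_p,\tau_p)$. So this is a gadget with parameter $\omega$ and maximum degree at most $\Delta$. By Fact~\ref{fact:channel} with $\theta=\lambda^k$, it has $\chi_\rho(P)>2$. It remains to show that $\cK(q,\Delta)$ realizes it.

We build the couplers from paths. Consider a path with $\ell=k_1+k_2$ edges, where $|k_1-k_2|\leq1$. Give the vertex at distance $k_1$ from its first end an extra neighbor precolored $c_0$. If the ends have colors $x$ and $y$, the number of colorings is proportional to
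\[
\Pi_\ell(x,y)-\Pi_{k_1}(x,c_0)\Pi_{k_2}(y,c_0)
=\frac{q-1}{q^2}-\frac{u(x)+v(y)}q-u(x)v(y)+\lambda^\ell\Big(\I[x=y]-\frac1q\Big),
\]
where $u=\lambda^{k_1}(\I_{c_0}-1/q)$ and $v=\lambda^{k_2}(\I_{c_0}-1/q)$. Expand the logarithm to second order in $u$ and $v$. Apart from a constant and from one-variable terms that tend to zero as $\ell\to\infty$, it equals
\[
\lambda^\ell\,\frac{q^2}{q-1}\Big(\I[x=y]-\frac q{q-1}\,\I_{c_0}(x)\I_{c_0}(y)\Big)+o(|\lambda|^\ell).
\]
For a plain path with $\ell+1$ edges, the logarithm is a constant plus $-\lambda^\ell\frac q{q-1}\I[x=y]+o(|\lambda|^\ell)$. So $q$ plain paths cancel the term $\I[x=y]$ of one path of the first kind. What remains is
\[
-\lambda^\ell\,\frac{q^3}{(q-1)^2}\,\I_{c_0}(x)\I_{c_0}(y)+o(|\lambda|^\ell).
\]
Up to one-variable terms that tend to zero, these $s=q+1$ paths therefore form a coupler of strength $|\lambda|^\ell q^3/(q-1)^2$. Its sign is positive for odd $\ell$ and negative for even $\ell$.

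To realize a network, insert these paths between the appropriate terminals. Each joint of type $p$ then needs the field $h_p$, plus a correction for the one-variable terms if it is the end of a path. For large $\ell$ the total has norm at most $r$, and only finitely many different fields occur. By Lemma~\ref{lem:dense}, each is exerted within any fixed accuracy by a tree of constant size, which we attach to the joint. Each path and each tree also contributes a known constant factor. A joint now has degree at most $4\leq\Delta$, and every vertex of the added paths and trees has degree at most three. So the resulting instance lies in $\cK(q,\Delta)$, and Proposition~\ref{prop:hard} applies.
\end{proof}

\subsection{Deleting Vertices by Observation: Proof of Lemma~\ref{lem:colpoly}}

Assume $q\geq\Delta+2$ and $\Lambda=\Lambda(q,\Delta)<\infty$. We use the following local inequality.

\begin{fact}\label{fact:local}
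There is a constant $C_0$ such that for every $\mu\in\cK(q,\Delta)$, every set $B$ of at most $\Delta$ free vertices, and every function $\phi$ of $\sigma_B$,
\[
\Var\phi\leq C_0\sum_{u\in B}\E\Var(\phi\mid\sigma_{B\setminus u}).
\]
\end{fact}
\begin{proof}
Every proper coloring of $B$ that is compatible with the precolored vertices extends greedily to the whole graph. So the support of $\sigma_B$ is the set of these colorings. It has bounded size, and it is connected by single-site changes because $q\geq\Delta+2$. Each of its points has probability at least $\beta^{\Delta}$ by Fact~\ref{fact:marginal}.
\end{proof}

Call a set of free vertices \emph{separated} if its elements have pairwise distance at least three. Our plan is to remove one separated set at a polynomial cost, and to repeat this a constant number of times.

Fix an instance $\mu$ and a separated set $U$. For $v\in U$, let $N(v)$ be the set of free neighbors of $v$. These sets are disjoint from each other and from $U$. Let $a_v=a_v(\sigma_{N(v)})\in[1,q]$ be the number of colors available at $v$. The marginal law of $\sigma_{V\setminus U}$ is supported on the proper colorings of $G-U$, and is proportional to $\prod_{v\in U}a_v$.

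Given $\sigma$, we make an independent \textbf{observation} $Y_v$ for each $v\in U$:
\begin{enumerate}
\item For each $u\in N(v)$, with probability $1/(\Delta a_v)$, reveal the name of $u$ and the colors on $N(v)\setminus u$. We then say that $Y_v$ \emph{spares} $u$.
\item With the remaining probability, reveal all the colors on $N(v)$.
\end{enumerate}
The likelihood of the first kind of outcome cancels the factor $a_v$. After the second kind, $a_v$ is a constant. So for $S\subseteq U$, the law of $\sigma_{V\setminus U}$ given $Y_S$ is a marginal of another instance in $\cK(q,\Delta)$. This instance is obtained by \emph{deleting} the vertices of $S$ and precoloring the revealed vertices. Every spared vertex has lost a neighbor, so it is a port of this instance.

\begin{lemma}\label{lem:localize}
For every function $g$ of $\sigma_{V\setminus U}$, we have $\Var g\leq2(2n)^{O(\Lambda)}\,\E\Var(g\mid Y_U)$.
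\end{lemma}
\begin{proof}
For $S\subseteq U$, let $D(S)=\E\Var(g\mid Y_S)$. For $v\in S$, define
\[
I(v,S)=\sum_{u\in N(v)}\E\Big[\I[Y_v\text{ spares }u]\cdot\Var\big(\E[g\mid Y_S,\sigma_u]\,\big|\,Y_S\big)\Big].
\]
The spared vertices are distinct ports of the instance conditioned on $Y_S$. So Fact~\ref{fact:dual} gives
\begin{equation}\label{eq:ports}
\sum_{v\in S}I(v,S)\leq\Lambda D(S).
\end{equation}

Next, we compare the information gained from one more observation with the port that it may create. Fix $v\in U\setminus S$, and let $\phi=\E[g\mid Y_S,\sigma_{N(v)}]$. Given $\sigma_{N(v)}$, the observation $Y_v$ is independent of $g$ and $Y_S$. Hence $\E[g\mid Y_{S\cup v}]=\E[\phi\mid Y_{S\cup v}]$. Applying Fact~\ref{fact:local} to the instance conditioned on $Y_S$, we obtain
\[
D(S)-D(S\cup v)\leq\E\Var(\phi\mid Y_S)\leq C_0\sum_{u\in N(v)}\E\Var(\phi\mid Y_S,\sigma_{N(v)\setminus u}).
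\]
On the event that $Y_v$ spares $u$, we have $\E[g\mid Y_{S\cup v},\sigma_u]=\phi$. On the same event, $\E[g\mid Y_{S\cup v}]$ is a function $\psi_u$ of $Y_S$ and $\sigma_{N(v)\setminus u}$. The event has probability at least $1/(\Delta q)$ given $\sigma$ and $Y_S$. Therefore
\[
I(v,S\cup v)=\sum_{u}\E\big[\I[Y_v\text{ spares }u](\phi-\psi_u)^2\big]
\geq\frac1{\Delta q}\sum_u\E\Var(\phi\mid Y_S,\sigma_{N(v)\setminus u}).
\]
With $C_1=C_0\Delta q$, the last two displays give
\begin{equation}\label{eq:gain}
D(S)-D(S\cup v)\leq C_1I(v,S\cup v).
\end{equation}

Now let $S_t$ contain each vertex of $U$ independently with probability $t$, and put $W(t)=\E D(S_t)$. Differentiating in $t$, and then using \eqref{eq:gain} and \eqref{eq:ports}, we get
\[
-W'(t)=\sum_{v\in U}\E\big[D(S_t\setminus v)-D(S_t\cup v)\big]
\leq C_1\sum_{v\in U}\E I(v,S_t\cup v)
=\frac{C_1}t\,\E\sum_{v\in S_t}I(v,S_t)\leq\frac{C_1\Lambda}t\,W(t).
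\]
Integrating from $t=1/(2n)$ to $t=1$ gives $W(1/(2n))\leq(2n)^{C_1\Lambda}W(1)$. The set $S_{1/(2n)}$ is empty with probability at least $1/2$, so $\Var g\leq2W(1/(2n))$. Finally, $W(1)=\E\Var(g\mid Y_U)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:colpoly}]
Fix $n$. Let $A_j$ be the least constant such that $\Var f\leq A_j\cE(f)$ for all instances in $\cK(q,\Delta)$ that have at most $n$ free vertices, and whose free vertices can be partitioned into $j$ separated sets. We have $A_0=0$. A greedy coloring of the square of the graph shows that $j=\Delta^2+1$ covers all instances. So it suffices to prove $A_j\leq1+n^{O(1)}A_{j-1}$.

Let $U$ be one of the $j$ sets, and let $g=\E[f\mid\sigma_{V\setminus U}]$. The colors on $U$ are independent given the others, so the Efron--Stein inequality gives
\[
\Var f\leq\cE_\mu(f)+\Var g.
\]
In the instance conditioned on $Y_U$, all of $U$ has been deleted, and distances have not decreased. So its free vertices can be partitioned into $j-1$ separated sets. By Lemma~\ref{lem:localize}, with $w$ ranging over the free vertices outside $U$,
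\[
\Var g\leq n^{O(1)}A_{j-1}\sum_{w}\E\Var(g\mid Y_U,\sigma_{V\setminus(U\cup w)})
\leq n^{O(1)}A_{j-1}\sum_{w}\E\Var(g\mid\sigma_{V\setminus(U\cup w)}).
\]

It remains to bound the last sum by $O(\cE_\mu(f))$. Let $B_w$ consist of $w$ and its neighbor in $U$, if it has one. Let $f_w=\E[f\mid\sigma_{V\setminus B_w}]$. The function $\E[f_w\mid\sigma_{V\setminus U}]$ does not depend on $\sigma_w$, since no vertex of $U\setminus B_w$ is adjacent to $w$. Using it as an approximation to $g$, and then Jensen's inequality and Fact~\ref{fact:local}, we get
\[
\E\Var(g\mid\sigma_{V\setminus(U\cup w)})\leq\E(f-f_w)^2\leq C_0\sum_{u\in B_w}\E\Var(f\mid\sigma_{V\setminus u}).
\]
Each vertex lies in at most $\Delta$ of the sets $B_w$. So the sum over $w$ is at most $C_0\Delta\,\cE_\mu(f)$, as required.
\end{proof}

\section{Future Directions}

The main open problem is to prove that $\Lambda(q,\Delta)<\infty$ for all $q\geq\Delta+2$. By Corollary~\ref{cor:equiv}, any subexponential mixing bound for any local chain on $\cK(q,\Delta)$ would now suffice. It would also be interesting to know whether precolored vertices can be removed from the hypotheses.

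Our constants depend badly on $\Delta$, and our results say nothing when the degree grows with $n$. Finally, Theorem~\ref{thm:colorings} gives optimal mixing only after the degree is lowered by one. We do not know whether some pair $(q,\Delta)$ with $q\geq\Delta+2$ is critical, in the sense that its worst-case mixing time is polynomial but not $O(n\log n)$.

{\small
\begin{thebibliography}{BCCPSV22}
\bibitem[AJKPV24]{AJKPV24} N. Anari, V. Jain, F. Koehler, H. T. Pham, and T.-D. Vuong. Universality of spectral independence with applications to fast mixing in spin glasses. SODA, 2024.
\bibitem[AK00]{AK00} P. Alimonti and V. Kann. Some APX-completeness results for cubic graphs. \emph{Theoret. Comput. Sci.} 237, 2000.
\bibitem[ALO20]{ALO20} N. Anari, K. Liu, and S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. FOCS, 2020.
\bibitem[BCCPSV22]{BCCPSV22} A. Blanca, P. Caputo, Z. Chen, D. Parisi, D. \v{S}tefankovi\v{c}, and E. Vigoda. On mixing of Markov chains: coupling, spectral independence, and entropy factorization. SODA, 2022.
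\bibitem[CCYZ25]{CCYZ25} X. Chen, Z. Chen, Y. Yin, and X. Zhang. Rapid mixing at the uniqueness threshold. STOC, 2025.
\bibitem[CDMPP19]{CDMPP19} S. Chen, M. Delcourt, A. Moitra, G. Perarnau, and L. Postle. Improved bounds for randomly sampling colorings via linear programming. SODA, 2019.
\bibitem[CE22]{CE22} Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. FOCS, 2022.
\bibitem[CJMYZ26]{CJMYZ26} X. Chen, Z. Ju, T. Miao, Y. Yin, and X. Zhang. Edge-tilting field dynamics: rapid mixing at the uniqueness threshold and optimal mixing for Swendsen-Wang dynamics. arXiv:2604.10525, 2026.
\bibitem[CL26]{CL26} X. Chen and K. Liu. A spectral local-to-global principle for spin systems on graphs with girth at least five. arXiv:2608.25491, 2026.
\bibitem[CLV21]{CLV21} Z. Chen, K. Liu, and E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. STOC, 2021.
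\bibitem[CV25]{CV25} C. Carlson and E. Vigoda. Flip dynamics for sampling colorings: improving $(11/6-\epsilon)$ using a simple metric. SODA, 2025.
\bibitem[Dan67]{Dan67} J. M. Danskin. \emph{The Theory of Max-Min}. Springer, 1967.
\bibitem[DFJ02]{DFJ02} M. Dyer, A. Frieze, and M. Jerrum. On counting independent sets in sparse graphs. \emph{SIAM J. Comput.} 31, 2002.
\bibitem[DS87]{DS87} R. L. Dobrushin and S. B. Shlosman. Completely analytical interactions: constructive description. \emph{J. Stat. Phys.} 46, 1987.
\bibitem[GKK24]{GKK24} A. Galanis, A. Kalavasis, and A. V. Kandiros. On sampling from Ising models with spectral constraints. arXiv:2407.07645, 2024.
\bibitem[G\v{S}V15]{GSV15} A. Galanis, D. \v{S}tefankovi\v{c}, and E. Vigoda. Inapproximability for antiferromagnetic spin systems in the tree non-uniqueness region. \emph{J. ACM} 62, 2015.
\bibitem[G\v{S}V20]{GSV20} A. Galanis, D. \v{S}tefankovi\v{c}, and E. Vigoda. The complexity of approximating averages on bounded-degree graphs. FOCS, 2020.
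\bibitem[Haq26]{Haq26} A. Haqi. Sampling line-graph colorings with constant extra colors. arXiv:2609.27440, 2026.
\bibitem[Jer95]{Jer95} M. Jerrum. A very simple algorithm for estimating the number of $k$-colorings of a low-degree graph. \emph{Random Structures Algorithms} 7, 1995.
\bibitem[JVV86]{JVV86} M. Jerrum, L. Valiant, and V. Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.} 43, 1986.
\bibitem[Kun24]{Kun24} D. Kunisky. Optimality of Glauber dynamics for general-purpose Ising model sampling and free energy approximation. SODA, 2024.
\bibitem[Liu21]{Liu21} K. Liu. From coupling to spectral independence and blackbox comparison with the down-up walk. APPROX/RANDOM, 2021.
\bibitem[LO26]{LO26} A. Li and S. Oveis Gharan. Local-to-global theorems based on cones with applications to graph coloring. arXiv:2610.37721, 2026.
\bibitem[LPW17]{LPW17} D. A. Levin, Y. Peres, and E. L. Wilmer. \emph{Markov Chains and Mixing Times}, second edition. AMS, 2017.
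\bibitem[Opp18]{Opp18} I. Oppenheim. Local spectral expansion approach to high dimensional expanders, part I: descent of spectral gaps. \emph{Discrete Comput. Geom.} 59, 2018.
\bibitem[Sly10]{Sly10} A. Sly. Computational transition at the uniqueness threshold. FOCS, 2010.
\bibitem[SS14]{SS14} A. Sly and N. Sun. Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.} 42, 2014.
\bibitem[Vig00]{Vig00} E. Vigoda. Improved bounds for sampling colorings. \emph{J. Math. Phys.} 41, 2000.
\bibitem[Wei06]{Wei06} D. Weitz. Counting independent sets up to the tree threshold. STOC, 2006.
\bibitem[Yan26]{Yan26} X. Yang. Glauber dynamics for sampling colorings: rapid mixing above $(1+1/e)\Delta$ via hidden hard-core models. arXiv:2611.04699, 2026.
\bibitem[ZCH10]{ZCH10} H. Zhu, L. Chen, and M. Hayashi. Additivity and non-additivity of multipartite entanglement measures. \emph{New J. Phys.} 12, 2010.
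\end{thebibliography}
}

\end{document}
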